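\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bD}{\mathbf D}
\newcommand{\bA}{\mathbf A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\ls}{\lesssim}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\sa}{\mathsf a}
\newcommand{\ssb}{\mathsf b}
\newcommand{\ssc}{\mathsf c}
\newcommand{\se}{\mathsf e}
\newcommand{\ssp}{\mathsf p}
\newcommand{\sB}{\mathsf B}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\pfstep}[1]{\vskip.5em\noindent{\bf #1.}}

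\begin{document}
\title[]{Explicit a priori bounds for the $(4+1)$-dimensional Maxwell-Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy critical Maxwell-Klein-Gordon system in the Coulomb gauge. Oh and Tataru proved that a solution with energy $E$ and energy dispersion at most $\eps(E)$ has scattering norm at most $F(E)$. Krieger and L\"uhrmann bounded the scattering norm of every solution by some $K(E)$. None of these functions was explicit. We show that $F(E)$ and $1/\eps(E)$ can be taken polynomial in $E$, and that $K(E)\le\exp((2+E)^C)$. The proofs use neither induction on energy nor compactness.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $A$ be a real 1-form and $\phi$ a complex function on $\R^{1+4}$, with metric $\mathrm{diag}(-1,1,1,1,1)$. Put
\[
F_{\alpha\beta}=\rd_\alpha A_\beta-\rd_\beta A_\alpha,\quad \bD_\alpha=\rd_\alpha+iA_\alpha,\quad \Box_A=\bD^\alpha\bD_\alpha,\quad J_\alpha=-\mathrm{Im}(\phi\overline{\bD_\alpha\phi}).
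\]
The massless \emph{Maxwell-Klein-Gordon system} (MKG) reads $\rd^\beta F_{\alpha\beta}=-J_\alpha$, $\Box_A\phi=0$. Its conserved energy
\[
\mathcal E[A,\phi]=\int_{\R^4}\frac14\sum_{\alpha,\beta}F_{\alpha\beta}^2+\frac12\sum_\alpha|\bD_\alpha\phi|^2\,dx
\]
is scale invariant. In the Coulomb gauge $\rd^jA_j=0$ the system, then called MKG-CG, becomes
\begin{equation}\label{MKG}
\Box A_x=\mathcal PJ_x,\qquad\Box_A\phi=0,\qquad\Delta A_0=J_0,\qquad\Delta\rd_tA_0=\rd^jJ_j,
\end{equation}
with $\mathcal P$ the Leray projection. A finite energy solution is \emph{admissible} if, on compact time intervals, it is a limit of classical solutions in the energy topology. Solutions are measured in the space-time norms $S^1$ and $Y^1$, recalled in Section~\ref{s:spaces}. The $S^1$ norm dominates the Strichartz norms.

Small energy solutions are global by work of Krieger, Sterbenz and Tataru \cite{KST}, which followed the high dimensional result of Rodnianski and Tao \cite{RT}. For large energy, global existence and scattering were obtained by Oh and Tataru \cite{OT1,OT2,OT3} and by Krieger and L\"uhrmann \cite{KL}. The former approach rests on the energy dispersion norm
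\[
\|\phi\|_{ED(I)}=\sup_k2^{-k}\|(P_k\phi,2^{-k}P_k\rd_t\phi)\|_{L^\infty(I\times\R^4)},
\]
which originates in \cite{ST}, and on the following theorem.

\begin{theorem}[{\cite[Theorem 1.5]{OT2}}]\label{t:OT}
There are positive functions $\eps(E)$, $F(E)$ such that any admissible solution to MKG-CG on $I$ with energy at most $E$ and $\|\phi\|_{ED(I)}\le\eps(E)$ obeys $\|(A_x,\phi)\|_{S^1[I]}\le F(E)$.
\end{theorem}

Its proof is an induction on energy, and gives no explicit form for $\eps$ or $F$. In \cite{OT3} a compactness argument then shows that each solution has finite $S^1$ norm. The strongest bound known to us is that of \cite{KL}, namely $\|(A_x,\phi)\|_{S^1}\le K(E)$ for all solutions. It is proved by contradiction, and says nothing about the growth of $K$.

Our first result is that Theorem~\ref{t:OT} holds with polynomial constants.

\begin{theorem}[Polynomial bound for energy dispersed solutions]\label{t:ed}
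There is an absolute constant $C$ such that any admissible solution to MKG-CG on an interval $I$, with energy at most $E$ and $\|\phi\|_{ED(I)}\le(2+E)^{-C}$, obeys
\[
\|A_0\|_{Y^1[I]}+\|(A_x,\phi)\|_{S^1[I]}\le(2+E)^C.
\]
\end{theorem}

Our second result removes the dispersion hypothesis at the cost of one exponential.

\begin{theorem}[Exponential bound for all solutions]\label{t:main}
There is an absolute constant $C$ such that any admissible solution to MKG-CG on an interval $I$, with energy at most $E$, obeys
\[
\|A_0\|_{Y^1[I]}+\|(A_x,\phi)\|_{S^1[I]}\le\exp\big((2+E)^C\big).
\]
\end{theorem}

\begin{remark}
Theorem~\ref{t:main} has the same form as Tao's bound \cite{Tao} for the scalar equation $\Box u=u^5$ on $\R^{1+3}$; see also Nakanishi \cite{Na}. For that equation a polynomial bound is tentatively conjectured in \cite{Tao}. We have not been able to prove or disprove a polynomial bound for general MKG waves. In our argument the exponential enters only in the final counting step of Section~\ref{s:conc}. We make no attempt to compute $C$.
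\end{remark}

\begin{remark}
We take as given the local theory of \cite{OT1}, and the function spaces and multilinear estimates of \cite{KST,OT2}, whose constants are absolute. These inputs are stated below. We do not use Theorem~\ref{t:OT}, \cite{OT3} or \cite{KL}. Together with the continuation criterion \cite[Theorem 1.6]{OT2}, Theorem~\ref{t:main} therefore gives another proof of global existence and scattering.
\end{remark}

The proofs have three parts.
\begin{description}
\item[Interaction bounds] Small energy dispersion does not make the potential generated by $\phi$ perturbative, since many small dyadic contributions add up. This is why \cite{OT2} inducts on energy. Instead we use that the potential is real, and control its effect with a two-particle Morawetz identity. Such identities go back to \cite{CKSTT}. Their use for bilinear $L^2$ bounds is due to Planchon and Vega \cite{PV}; it was adapted to magnetic Schr\"odinger equations by Smith \cite{Sm}, and developed further by Ifrim and Tataru \cite{IT}.
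\item[Counting concentrations] We show that only polynomially many scales can carry concentration near a given time. The monotonicity formula behind this is the one of \cite{OT3}, modeled on \cite{ST}. To make it effective we let the vertex of the cone move, and replace the rigidity argument by a direct bound on the Maxwell Lagrangian. The passage from scales to time intervals is in the spirit of \cite{Bo,Tao}.
\item[The magnetic flow] We prove that the paradifferential flow of a large free Maxwell field obeys polynomial bounds. The phase in our parametrix is that of \cite{RT,KST}, and the use of a large frequency gap comes from \cite{ST,OT2}. To keep track of the constants, we place the parametrix in a Banach algebra of operator valued functions.
\end{description}

\subsection{Notation and Conventions}
All implicit constants, as well as $C\gg1$ and $0<c\ll1$, are absolute and may change from line to line. We write $\nabla=\nabla_{t,x}$, $D=-i\nabla_x$ and $D_t=-i\rd_t$. The multipliers $P_k$, $Q_j$ and $P^\om_l$ localize to $2^{k-1}\le|\xi|\le2^{k+1}$, to $||\tau|-|\xi||\approx2^j$, and to the sector of aperture $2^l$ about $\om$. We abbreviate $\phi_k=P_k\phi$ and $A_{<k}=P_{<k}A$.

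We set $M=2+E$. By \cite[Proposition 2.1]{OT2} and its proof, together with \eqref{MKG}, at every time
\begin{equation}\label{fixed}
\|\nabla(A,\phi)\|_{L^2}+\|A\|_{L^4}+\|\phi\|_{L^4}^2\ls M.
\end{equation}
On compact intervals, admissible solutions are limits of classical ones in $Y^1\times S^1$, and hence in $ED$; see \cite{OT1} and \cite[Theorem 1.4]{OT2}. So from now on solutions are classical and intervals are compact. Statement numbers in \cite{OT2} refer to the arXiv version of March 2015.

\subsection{Structure of the paper}
Section~\ref{s:spaces} introduces the function spaces. Section~\ref{s:dec} lists the multilinear estimates we borrow, and states our linear estimate. Section~\ref{s:structure} draws the consequences of small energy dispersion. Theorems~\ref{t:ed} and~\ref{t:main} are proved in Sections~\ref{s:inter} and~\ref{s:conc}. The linear estimate is proved in Section~\ref{s:para}.

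\section{Space-time function spaces}\label{s:spaces}
\subsection{The $S^1$, $N$ and $Y^1$ spaces}
We follow \cite{KST} and \cite[Section 3]{OT2}. The norms $S$, $S^1$, $N$, $W$ are the $\ell^2$ sums of their dyadic pieces. With $\|u\|_{X_p^{0,b}}=\|2^{bj}Q_ju\|_{\ell^p_jL^2L^2}$, we have
\begin{gather*}
N_k=L^1L^2+X_1^{0,-\frac12},\qquad\|f\|_{W_k}=2^{-\frac k2}\|f\|_{L^2L^2}+2^{-\frac{4k}9}\|f\|_{L^{9/5}L^2},\\
\|\phi\|_{S_k^1}=\|\nabla\phi\|_{S_k}+\|\Box\phi\|_{W_k},\qquad\|A_0\|_{Y^1}=\|\nabla A_0\|_{L^\infty L^2\cap L^2\dot H^{1/2}}.
\end{gather*}
The space $S_k$ is the $L^2$-normalized rescaling of $S_0$. Up to equivalence,\footnote{As in \cite{KST}, time derivatives enter through the factor $\nabla$ in $S^1_k$.}
\begin{align*}
\|u\|_{S_0}&=\|u\|_{L^\infty L^2\cap L^2L^6}+\|u\|_{X_\infty^{0,1/2}}+\sup_{l<0}\|u\|_{S(l)},\\
\|u\|_{S(l)}^2&=\sum_\om\sup_{\mu,\mu'}\sum_{\cC}\|P_\cC P_l^\om Q_{<2l}u\|_Z^2,\\
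\|v\|_Z&=\|v\|_{L^\infty L^2\cap L^2L^6}+\|v\|_{NE}+\mu^{-1}\|v\|_{L^2L^\infty}+\mu'^{-\frac32}\|v\|_{PW}.
\end{align*}
Here $\mu'\le\mu\le1$ and $2^{2l}\le\mu'\le2^l$, and $\cC$ runs over a finitely overlapping cover by radial boxes of size $\mu\times\mu'^3$. The $NE$ norm is the supremum, over null hyperplanes, of the $L^2$ norm of the tangential derivatives. For $v$ supported in $\pm\tau>0$, the $PW$ norm is the infimum of $\int\|v^{\om'}\|\,d\om'$ over decompositions $v=\int_{|\om'-\om|\le2^l}v^{\om'}d\om'$. Each $v^{\om'}$ is measured in $L^2$ in the variable $t\pm\om'\cdot x$, and in $L^\infty$ on its level sets.

One has $X_1^{0,1/2}\subset S_0$, and so
\begin{equation}\label{Sl}
\|u\|_{S(l)}\ls2^l\|u\|_{L^2L^2}.
\end{equation}
We also need
\begin{equation}\label{sector}
\sum_\om\|P_l^\om\nabla\phi_k\|_{L^2L^\infty}^2\ls2^l2^{3k}\|\phi_k\|_{S^1}^2.
\end{equation}
This follows from Bernstein's inequality, applied to the $L^2L^6$ part of $S(l)$ for modulations below $2^{k+2l}$, and to $X_\infty^{0,1/2}$ for the rest.

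\subsection{Interval localization}
Norms on an interval $I$ are defined by restriction. By \cite[Proposition 3.3]{OT2}, multiplication by $1_I$ is bounded on $S$ and $N$, and extension by free waves realizes the $S^1[I]$ norm up to a constant. Moreover, for $t_0\in I$ and any partition $I=\bigcup I_n$,
\begin{equation}\label{lin}
\|\phi\|_{S^1[I]}\ls\|\nabla\phi(t_0)\|_{L^2}+\|\Box\phi\|_{(N\cap W)[I]},\qquad\|\phi\|_{S^1[I]}^2\ls\sum_n\|\phi\|_{S^1[I_n]}^2.
\end{equation}
A classical solution has $S^1$ norm $O(M)$ on all sufficiently short subintervals of $I$. Adding such intervals one at a time gives a \emph{bootstrap principle}. Let $X\ge CM$. If $\|\phi\|_{S^1[I']}\le X^2$ implies $\|\phi\|_{S^1[I']}\le X$ for every $I'\subset I$, then $\|\phi\|_{S^1[I]}\le X$.

\subsection{Two spaces of vector valued functions}
For a function of $t\in\R$ with values in a Banach space, let
\begin{align*}
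\|f\|_\cX&=\|f\|_{L^\infty}+\sup_{s\ne0}|s|^{-\frac12}\|f(\cdot+s)-f\|_{L^2},\\
\|f\|_\cN&=\inf\Big\{\|f_*\|_{L^1}+\sum_j2^{-\frac j2}\|f_j\|_{L^2}:\ f=f_*+\sum_jf_j,\ \ \mathrm{supp}\,\hat f_j\subset\{|\tau|\ge2^j\}\Big\}.
\end{align*}
We allow Dirac masses in $f_*$; they will only be multiplied by continuous functions. The $\cX_\pm$ and $\cN_\pm$ norms of $u(t,x)$ are the $\cX$ and $\cN$ norms of $e^{\mp it|D|}u(t)\in L^2(\R^4)$.

\begin{lemma}\label{l:XN}
\begin{enumerate}
\item A bounded bilinear map of Banach spaces induces bounded maps $\cX\times\cX\to\cX$ and $\cX\times\cN\to\cN$.
\item For bounded, compactly supported, Hilbert space valued $f$ and $g$, we have $|\int\br{f,g}dt|\ls\|f\|_\cN\|g\|_\cX$.
\item For such $f$ we have $\|f\|_\cX\ls\|f'\|_\cN$. Also $f(t)=\int c_\lambda(t)g_\lambda\,d\lambda$ for some measure $d\lambda$, with scalars $|c_\lambda(t)|\le1$ and $\int\|g_\lambda\|d\lambda\ls\|f'\|_\cN$.
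\item $N_k\subset\cN_\pm$, $\cX_\pm\subset X_\infty^{0,1/2}$, and $\|(|D|\pm D_t)\phi_k\|_{\cX_\pm}\ls\|\phi_k\|_{S^1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first map in (1) is bounded by the Leibniz rule for differences. Given $g\in\cX$, split $g=g_{<j}+g_{\ge j}$ by a smooth cutoff, with $g_{<j}$ at time frequencies at most $2^{j-1}$. Then $\|g_{\ge j}\|_{L^2}\ls2^{-j/2}\|g\|_\cX$. So $f_jg_{\ge j}\in L^1$, while $f_jg_{<j}\in L^2$ has frequency at least $2^{j-1}$. This proves (1) and, after mollifying $g$, also (2).

For (3), decompose $f'=f_*+\sum f_j$. The primitive of $f_*$ is a superposition of step functions. The $L^2$ primitive $G_j$ of $f_j$ obeys
\[
\|\hat G_j\|_{L^1}\ls2^{-j/2}\|f_j\|_{L^2},\qquad\|G_j(\cdot+s)-G_j\|_{L^2}\ls\min(|s|,2^{-j})\|f_j\|_{L^2}.
\]
The constant of integration is controlled by evaluating where $f=0$.

For Hilbert space valued $f$, Plancherel's theorem shows that the second term of $\|f\|_\cX$ is comparable to $\sup_j2^{j/2}\|f_{\ge j}\|_{L^2}$. The inclusions in (4) now follow from $|\tau\mp|\xi||\ge||\tau|-|\xi||$. For the last bound, use $X_\infty^{0,1/2}$ where $|\tau\mp|\xi||\ll2^k$, and $(D_t\mp|D|)(|D|\pm D_t)=\pm\Box$ elsewhere.
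\end{proof}

\section{The decomposition of the nonlinearity}\label{s:dec}
Let $J_\alpha(\psi,\psi',B)$ be the symmetric real bilinear form in $(\psi,\psi')$ with
\[
J_\alpha(\psi,\psi,B)=-\mathrm{Im}(\psi\,\rd_\alpha\bar\psi)+B_\alpha|\psi|^2.
\]
Given an initial time, \eqref{MKG} yields
\begin{equation}\label{Adec}
A=A^{free}+\bA^2(\phi,\phi)+\bA^3.
\end{equation}
Here $A_x^{free}$ is the free wave with the data of $A_x$, and $A_0^{free}=0$. The terms $\bA^2$ and $\bA^3$ are the quadratic and cubic parts of $(\Delta^{-1}J_0,\Box^{-1}\mathcal PJ_x)$, where $\Box^{-1}$ has zero data.

For a real 1-form $B$ with $\rd^jB_j=0$, and $m\ge5$, put
\[
[B]=\|B_x\|_{S^1}+\|B_0\|_{Y^1},\quad\Diff_B^m\psi=2i\sum_kB^\alpha_{<k-m}\rd_\alpha\psi_k,\quad\cM_B^m=\Box_B-\Box-\Diff_B^m.
\]

\begin{proposition}[\cite{KST,OT2}]\label{p:black}
Parts (1)--(4) below hold on any interval, and (5)--(6) hold on $\R$.
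\begin{enumerate}
\item $\|\Box\bA_x^2(\psi,\psi)\|_{N\cap W}\ls\|\psi\|_{S^1}^2$.
\item $\|P_jB^\alpha\rd_\alpha\psi_k\|_N\ls2^{(1-c)(k-j)}[B]\|\psi_k\|_{S^1}$ for $j\le k-5$.
\item Let $\Gamma\ge2$ bound $[B]$, $\|\psi\|_{S^1}$ and $\|\psi'\|_{S^1}$. If $\|\psi\|_{ED}\le\eps\le1$, then
\[
\|(\Box_B-\Box)\psi\|_W+\|(J_0,|D|^{-1}\rd^jJ_j)(\psi,\psi',B)\|_{L^2\dot H^{-1/2}}\ls\Gamma^C\eps^c.
\]
\item If in addition $\|\Box\psi\|_W\le\eps$, then
\[
\|\cM_B^m\psi\|_N\ls2^{Cm}\Gamma^C\big(\eps^c\|B_x\|_{S^1}+\|\nabla B_0\|_{L^2\dot H^{1/2}}\big).
\]
\item If $B_0=0$, then $\|\Diff_B^m\psi\|_N\ls\sum_j(\|P_jB\|_{S^1}+\|P_j\Box B\|_{L^1L^2})\|\psi\|_{S^1}$.
\item For a suitable absolute constant $C_0$, let $V=\sum_jV^{(j)}$, where
\[
V^{(j)}=\sum_{|k_1-j|,|k_2-j|<m}P_j\big(\bA_0^2,\ Q_{>j-C_0m}\bA_x^2\big)(\phi_{k_1},\phi_{k_2}).
\]
Then $\|\Diff^m_{\bA^2(\phi,\phi)-V}\psi\|_N\ls2^{-cm}\|\phi\|_{S^1}^2\|\psi\|_{S^1}$ for all $\phi,\psi\in S^1$.
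\end{enumerate}
\end{proposition}

The sources in \cite{OT2} are as follows. Part (1) is in Propositions 4.1 and 4.4. Part (2) is Proposition 7.1 for $B_x$, and H\"older's inequality $L^2L^3\cdot L^2L^6\subset L^1L^2$ for $B_0$. Part (3) is in Propositions 4.5 and 4.10, and (4) is Proposition 4.6. Those statements measure smallness relative to $\|\psi\|_{S^1}$. They apply with a power of $\eps$ when $\|\psi\|_{S^1}\ge\eps^{1/2}$; otherwise the unconditional bounds in the same propositions suffice. Part (5) is Corollary 8.3, and (6) is the sum of Corollaries 8.6, 8.9 and 8.10.

For the free part of $A$ we need a polynomial version of \cite[Theorem 4.9]{OT2}.

\begin{theorem}\label{t:para}
Let $B$ be a real, divergence free, spatial free wave with $\|\nabla B\|_{L^2}\ls M$, and let $2^m\ge M^C$. If $\varphi$ is smooth on $I$ with frequency in $[2^{k-1},2^{k+1}]$, then
\[
\|\varphi\|_{S^1[I]}\le M^C\Big(\sum_{t\in\rd I}\|\nabla\varphi(t)\|_{L^2}+\|(\Box+2iB^j_{<k-m}\rd_j)\varphi\|_{N[I]}+\|\Box\varphi\|_{W[I]}\Big),
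\]
uniformly in $m$.
\end{theorem}
The proof occupies Section~\ref{s:para}.

\section{The structure of energy dispersed MKG waves}\label{s:structure}
We first note that $\phi$ controls $A$.

\begin{lemma}\label{l:A}
On any interval, $[A]\ls M^3(1+\|\phi\|_{S^1}^2)$.
\end{lemma}
\begin{proof}
We have $\|J\|_{L^2\dot H^{-1/2}}\ls\|\phi\|_{L^2L^8}\|\bD\phi\|_{L^\infty L^2}$, which handles $A_0$. Also
\[
\||\phi|^2A\|_{L^1L^2}\ls M\|\phi\|_{L^2L^8}^2,\qquad\||\phi|^2A\|_{L^\infty\dot H^{-1}}\ls M^3,
\]
and $W$ is controlled by interpolation. Now use Proposition~\ref{p:black}(1) and \eqref{lin}.
\end{proof}

For Theorem~\ref{t:main} we must allow concentration at frequencies that are too low to matter on $I$. So we assume only that
\begin{equation}\label{ED}
\|(\phi_k,2^{-k}\rd_t\phi_k)\|_{L^\infty(I\times\R^4)}\le\eps2^k\qquad\text{whenever }2^k|I|\ge\eps.
\end{equation}
This condition passes to subintervals. In this section and the next, we also assume $\|\phi\|_{S^1[I]}\le\Gamma$ for some $\Gamma\ge M$. The letter $\kappa$ stands for any quantity which is $O(\Gamma^C\eps^c)$.

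\begin{proposition}\label{p:structure}
The following bounds hold on $I$.
\begin{enumerate}
\item $\|\Box\phi\|_W+\|\nabla A_0\|_{L^2\dot H^{1/2}}\le\kappa$.
\item Let $B$ be $A$ or $A^{free}$, and let the multipliers $q_k(D)$ have kernels bounded in $L^1$. For $n\ge10$,
\[
\|P_{k-n}B^\alpha\,\rd_\alpha q_k(D)\phi_k\|_{\ell^2_kN}\le2^{Cn}\kappa.
\]
\item Let $\tilde P_k=P_l^\om P_k$ and $\theta=2^l$, or let $\tilde P_k=P_k$ and $\theta=1$. For $m\ge20$,
\[
\|(\Box+2iA^\alpha_{<k-m}\rd_\alpha)\tilde P_k\phi\|_{\ell^2_kN}\le\theta^{-1}2^{Cm}\kappa.
\]
\item $\|\Diff^m_{\bA^3}\psi\|_N\le\kappa\|\psi\|_{S^1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\phi=\phi^h+\phi^l$, where $\phi^l$ is the sum of the $\phi_k$ with $2^k|I|<\eps$. Then $\|\phi^h\|_{ED}\ls\eps$. By \eqref{fixed} and Bernstein's inequality,
\[
\sum_{2^k|I|<\eps}\big(\|\phi_k\|_{L^\infty L^\infty}+\|\nabla\phi_k\|_{L^\infty L^4}\big)\ls M\eps/|I|.
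\]
Hence $(\Box_A-\Box)\phi^l$, $J(\phi^l,\phi,A)$, $\cM^n_A\phi^l$ and the low frequency terms in (2) are all $O(M^3\eps)$ in $L^1L^2$. The first two are also $O(M^3)$ in $L^\infty L^{4/3}\subset L^\infty\dot H^{-1}$, so they are bounded by $\kappa$ in $W$.

(1). Combine the last remark with Proposition~\ref{p:black}(3) for $\psi=\phi^h$.

(2). For $\psi=q_k(D)\phi_k$ and $B'=P_{k-n}B$ we have $2iB'^\alpha\rd_\alpha\psi=(\cM_{B'}^{n+4}-\cM_{B'}^{n-4})\psi$. When $2^k|I|\ge\eps$, apply Proposition~\ref{p:black}(4) and (1). The square summation in $k$ is inherited from $B$.

(3). In the same way, $\|\cM_A^n\phi\|_N\le2^{Cn}\kappa$ for $n\ge m$. Apply $\tilde P_k$ to $\Box_A\phi=0$. By (2),
\[
\Box\tilde P_k\phi+2i\tilde P_k\big(A^\alpha_{<k-n}\rd_\alpha\phi_{[k-3,k+3]}\big)=O_{\ell^2N}(2^{Cn}\kappa).
\]
The kernel of $\tilde P_k$ has first moment $O(\theta^{-1}2^{-k})$. So $[\tilde P_k,P_jA^\alpha]\rd_\alpha\psi$ is $\theta^{-1}2^{-k}$ times an integrable superposition of products of translates of $\nabla_xP_jA^\alpha$ and $\rd_\alpha\psi$. By Proposition~\ref{p:black}(2), summed over $j<k-n$, moving $\tilde P_k$ inside costs $\theta^{-1}2^{-cn}\Gamma^C$. By (2), replacing $A_{<k-n}$ with $A_{<k-m}$ costs $2^{Cn}\kappa$. It remains to take $n-m$ to be a small multiple of $\log(1/\eps)$.

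(4). Let $a_k=2^{k/4}\|\phi_k\|_{L^4L^4}$ and $b_k=2^{k/6}\|P_kA\|_{L^2L^6}$. Both sequences are $O(\Gamma^C)$ in $\ell^2$. Moreover $\sup_ka_k\le\kappa$. For high $k$ this follows by interpolating \eqref{ED} with the Strichartz norm $L^{10/3}L^{10/3}$, and for low $k$ from H\"older's inequality in time. We claim that
\[
\|P_k(\phi_{k_1}\bar\phi_{k_2}P_{k_3}A)\|_{L^1L^2}\ls2^{-c\max|k-k_i|}a_{k_1}a_{k_2}b_{k_3}.
\]
To see this, dualize and start from the spatial exponents $(\frac{16}3,\frac{16}3,8,2)$. Slightly lower the exponent at the highest input frequency, raise the exponent at the lowest frequency, and use Bernstein's inequality.

Thus $G=|\phi|^2A$ obeys $\sum_k\|P_kG\|_{L^1L^2}\le\kappa$. The same argument with exponents $(4,4,4,4)$ gives $\sum_k\|P_kG\|_{L^\infty\dot H^{-1}}\ls\Gamma^C$, whence $\sum_k\|P_kG\|_W\le\kappa$. Now \eqref{lin} and Proposition~\ref{p:black}(5) handle $\bA^3_x$, extended by free waves. For $\bA_0^3$, use $\|\bA_0^3\|_{L^1L^\infty}\ls\sum_k\|P_kG\|_{L^1L^2}$.
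\end{proof}

\section{Interaction bounds}\label{s:inter}
\subsection{Half waves}
Suppose that $\varphi$ has frequency in $[\frac12,2]$ and $(\Box+2iB^\alpha\rd_\alpha)\varphi=f$. Then $u_\pm=(|D|\pm D_t)\varphi$ solve
\begin{equation}\label{half}
(D_t\mp|D|)u_\pm=\Big(\pm B_x\cdot\frac D{|D|}-B_0\Big)u_\pm+\Big(\pm B_x\cdot\frac D{|D|}+B_0\Big)u_\mp\pm f.
\end{equation}
The second term on the right is nonresonant.

\begin{lemma}\label{l:cross}
If $u$ has frequency in $[\frac12,2]$ and $n\ge10$, then
\[
\|B_{<-n}u\|_{\cN_\pm}\ls2^{-n/6}[B]\big(\|u\|_{\cX_\mp}+\|u\|_{L^2L^6}\big).
\]
If $B$ is a free wave, the $L^2L^6$ norm can be omitted.
\end{lemma}
\begin{proof}
Split $B_{<-n}=B'+B''$ and $u=u'+u''$ by smooth cutoffs, where $B'$ has $|\tau|\le\frac18$ and $u'$ has $|\tau\pm|\xi||\le\frac18$. Then $\|B'\|_{L^2L^\infty}\ls2^{-n/2}[B]$ and $\|u''\|_{L^2L^2}\ls\|u\|_{\cX_\mp}$. The bounds on $\rd_tB_0$ and $\Box B_x$ give $\|B''\|_{L^2L^3}\ls2^{-n/6}[B]$, and $B''=0$ for a free wave. So $B'u''$ and $B''u$ lie in $L^1L^2$. The term $B'u'$ lies in $L^2L^2$ and has $|\tau\mp|\xi||\ge\frac12$.
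\end{proof}

\subsection{A two-particle Morawetz estimate}
For functions $\Phi(t,x,y)$, such as $u\otimes u'=u(t,x)u'(t,y)$, put
\[
\|\Phi\|_{j,I}^2=\int_I\iint2^j\br{2^j(x-y)}^{-10}|\Phi|^2\,dx\,dy\,dt.
\]
Convolution in $x$ or $y$ with an $L^1$-normalized Schwartz kernel of scale $\ls2^{-j}$ is bounded in this norm.

\begin{lemma}\label{l:mor}
For $a=1,2$, let $u_a$ be localized to $|\xi|\approx2^{k_a}$, $|\xi/|\xi|-\om_a|\ls\theta$. Suppose that on $I$ it is a smooth solution of
\[
(D_t\mp_a|D|)u_a=(b_a+T_a)u_a+g_a.
\]
Here $b_a$ is a real function, and $T_a(t)$ is a symmetric operator whose kernel is bounded by $K_a(x-x')$, with $\int|y|K_a(y)dy\le\theta$. Put $v_a=\pm_a\om_a$ and
\[
e_a=\|u_a(\min I)\|_{L^2}+\Gamma^{-1}\|u_a\|_{\cX_{\pm_a}}+\Gamma^3\|g_a\|_{\cN_{\pm_a}}.
\]
There is an absolute constant $C_1$ such that if $|v_1-v_2|\ge C_1\theta$, then $\|u_1\otimes u_2\|_{j,I}\ls\theta^{-1}e_1e_2$ for all $j$.
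\end{lemma}
\begin{proof}
The energy identity and Lemma~\ref{l:XN}(2) give $\|u_a\|_{L^\infty L^2[I]}\ls e_a$. Set
\[
\Phi=1_Iu_1\otimes u_2,\qquad G=1_I(g_1\otimes u_2+u_1\otimes g_2),\qquad U(t)=e^{it(\pm_1|D_x|\pm_2|D_y|)}.
\]
We take $\cX$ and $\cN$ norms after applying $U(-t)$. By Lemma~\ref{l:XN}(1),
\[
\|\Phi\|_\cX\ls\Gamma^2e_1e_2,\qquad\|G\|_\cN\ls\Gamma^{-2}e_1e_2.
\]
Let $z=(x-y)\cdot(v_1-v_2)/|v_1-v_2|$ and
\[
Y^2=\sup_{z_0}\iiint\delta(z-z_0)|\Phi|^2\,dx\,dy\,dt.
\]
This is finite by Bernstein's inequality, and $\|\Phi\|_{j,I}\ls Y$. Fix $z_0$, and let $\Pi=1_{z>z_0}$.

\pfstep{Step 1: The identity}
On the Fourier support of $u_a$ we have $\pm_a|\xi|=v_a\cdot\xi+r_a(\xi)$, where $r_a$ is $2^{k_a}\theta^2$ times a real bump function adapted to the sector. The kernel of $r_a(D)$ has first moment $O(\theta)$, so we absorb it into $T_a$. The functions $b_a$ commute with $\Pi$. Therefore
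\[
\frac d{dt}\br{\Pi\Phi,\Phi}=-|v_1-v_2|\iint\delta(z-z_0)|\Phi|^2+\br{i[\Pi,T_1+T_2]\Phi,\Phi}+2\mathrm{Re}\br{iG,\Pi\Phi}.
\]
A translation by $y'$ changes $\Pi$ only where $|z-z_0|\le|y'|$. By Cauchy-Schwarz, the time integral of the commutator term is $O(\theta Y^2)$. We absorb it by taking $C_1$ large, and obtain
\begin{equation}\label{Y}
\theta Y^2\ls e_1^2e_2^2+\Gamma^{-2}e_1e_2\sup_{z_0}\|\Pi\Phi\|_\cX.
\end{equation}

\pfstep{Step 2: The bound $\|\Pi\Phi\|_\cX\ls\|\Phi\|_\cX+Y$}
It suffices to show that
\[
\|[\Pi,U(s)]\Phi\|_{L^2_{t,x,y}}\ls|s|^{1/2}Y.
\]
Write $\Phi=\sum_{n\ge0}\Phi_n$, with $\Phi_0$ supported in $|z-z_0|\le2|s|$ and $\Phi_n$ in $|z-z_0|\approx2^n|s|$. Then $\|\Phi_n\|_{L^2}\ls(2^n|s|)^{1/2}Y$.

Let $\chi$ be a smooth step function of $z$, of width $\approx2^n|s|$. Since the generator of $U$ has a Lipschitz symbol, $\|[\chi,U(s)]\|\ls2^{-n}$. If $f$ is supported in $z-z_0\gtrsim2^n|s|$, choose $\chi$ with $\chi f=f$ and $\Pi\chi=\chi$. Then $[\Pi,U(s)]f=(\Pi-1)[U(s),\chi]f$. The other side of the hyperplane is symmetric. So $\|[\Pi,U(s)]\Phi_n\|\ls2^{-n}\|\Phi_n\|$, and we can sum in $n$.

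Inserting this bound in \eqref{Y} gives $\theta Y^2\ls e_1^2e_2^2+e_1e_2Y$, which proves the lemma.
\end{proof}

We apply this to MKG waves. Fix $\theta=2^l$ with $\Gamma^{-1}\le\theta\ll1$, and let
\[
u_k^{\pm,\om}=2^{k/2}|D|^{-1/2}(|D|\pm D_t)P_l^\om\phi_k.
\]
Call $(\pm,\om)$ and $(\pm',\om')$ \emph{transversal} if $|(\pm\om)-(\pm'\om')|\ge C_1\theta$. For $I'\subset I$ put
\[
\cI(I')=\sum_{\text{transversal}}\ \sum_{j\le k+2}\|u_k^{\pm,\om}\otimes u_j^{\pm',\om'}\|_{j,I'}^2.
\]
This quantity is additive in $I'$. The point of the next proposition is that its total does not depend on $\Gamma$.

\begin{proposition}\label{p:inter}
If $\eps\le\Gamma^{-C}$, then $\cI(I)\ls\theta^{-8}M^4$. Moreover, for $I'\subset I$,
\begin{equation}\label{bil}
\Big(\sum_{j\le k+2}\|\nabla\phi_k\otimes\nabla\phi_j\|_{j,I'}^2\Big)^{1/2}\ls\theta^{-3}\cI(I')^{1/2}+\theta^{1/2}\|\phi\|_{S^1[I']}^2.
\end{equation}
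\end{proposition}
\begin{proof}
Extend $\phi$ and $A_x$ outside $I$ by free waves. Extend $A_0$ by applying $e^{-\mathrm{dist}(t,I)|D|}$ to its endpoint values. Then $[A]\ls\Gamma^C$ on $\R$.

Rescale to $k=0$, and apply $|D|^{-1/2}$ to \eqref{half} with $B=A_{<-n}$ and $\varphi=P^\om_l\phi_0$. We obtain an equation as in Lemma~\ref{l:mor}, with
\[
b=-B_0,\qquad T=\pm q(D)\,B_x\cdot D\,q(D),
\]
where $q\in C_c^\infty$ is real and equals $|\xi|^{-1/2}$ for $\frac14\le|\xi|\le4$. The operator $T$ is symmetric because $\rd^jB_j=0$. Its kernel has a majorant with first moment $O(\|B\|_{L^\infty})=O(2^{-n}M)$.

The source $g$ has three parts. The term $f$ is bounded by Proposition~\ref{p:structure}(3), and the nonresonant term by Lemma~\ref{l:cross}. The third part obeys
\[
\|[q(D),B_0]u_\pm\|_{L^1L^2}\ls\|\nabla_xB_0\|_{L^2L^3}\|u_\pm\|_{L^2L^6}\ls2^{-n/6}[A]\|\phi_0\|_{S^1}.
\]
So for each sign and sector, the sources have $\ell^2_k\cN_\pm$ norm at most $\theta^{-1}2^{Cn}\kappa+2^{-n/6}\Gamma^C$. Take $2^n$ to be a large power of $\Gamma$, and then take $\eps\le\Gamma^{-C}$. The numbers $e_k$ of Lemma~\ref{l:mor} then obey $\sum_ke_k^2\ls M^2$, by \eqref{fixed} and Lemma~\ref{l:XN}(4). There are $O(\theta^{-6})$ pairs of sectors, so $\cI(I)\ls\theta^{-8}M^4$.

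For \eqref{bil}, note that $\nabla\phi_k$ is obtained from $\sum_\om u_k^{\pm,\om}$ by smooth multipliers of order zero. The transversal pairs give the first term. Each $(\pm,\om)$ has $O(1)$ nontransversal partners. By Cauchy-Schwarz, these pairs contribute at most
\[
2^{-3j/2}\Big\|\Big(\sum_{\pm,\om}\|u_k^{\pm,\om}\|_{L^2_x}^2\Big)^{\frac12}\Big(\sum_{\pm,\om}\|u_j^{\pm,\om}\|_{L^\infty_x}^2\Big)^{\frac12}\Big\|_{L^2(I')}\ls\theta^{\frac12}\|\phi_k\|_{S^1[I']}\|\phi_j\|_{S^1[I']},
\]
where we used \eqref{sector}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ed}}
In view of Lemma~\ref{l:A}, the theorem follows from the next statement.

\begin{proposition}\label{p:ed}
If \eqref{ED} holds on $I$ with $\eps=M^{-C}$, for a large absolute constant $C$, then $\|\phi\|_{S^1[I]}\le M^C$.
\end{proposition}
\begin{proof}
Assume for now that $\|\phi\|_{S^1[I]}\le\Gamma$. Let $I'\subset I$ and $\mathsf S=\|\phi\|_{S^1[I']}$. We use \eqref{Adec} with the initial time in $I'$, and extend $\phi$ from $I'$ by free waves.

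\pfstep{Step 1: The potential $V$}
Put
\begin{align*}
\Theta_j(t,x)^2&=\int2^j\br{2^j(x-y)}^{-10}|\nabla\phi_j(t,y)|^2dy,\\
r_j(t)&=2^{j/2}\int\br{2^js}^{-2}\|\Box\phi_j(t+s)\|_{L^2}\,ds.
\end{align*}
Then $\|\Theta_j\|_{\ell^2L^2L^\infty}\ls\mathsf S$. By Proposition~\ref{p:structure}(1), $\|r_j\|_{\ell^2L^2}\le\kappa$. Duhamel's formula from time $t$ gives
\[
(|\phi_0|+|\nabla\phi_0|)(t+s,x+y)\ls\br{(s,y)}^C\big(\Theta_0(t,x)+r_0(t)\big),
\]
and similarly at other frequencies by scaling. The multiplier $P_0\Delta^{-1}$ has a Schwartz kernel in $x$. The multiplier $Q_{>-C_0m}P_0\Box^{-1}\mathcal P$ has a space-time kernel bounded by $2^{C_Lm}\br{(s,y)}^{-L}$ for every $L$. Hence the potential in Proposition~\ref{p:black}(6) obeys
\[
|V_{<k-m}|\ls2^{Cm}\sum_{j\le k}(\Theta_j^2+r_j^2).
\]
Since $\|\Theta_j\nabla\phi_k\|_{L^2L^2[I']}=\|\nabla\phi_k\otimes\nabla\phi_j\|_{j,I'}$, Cauchy-Schwarz and \eqref{bil} yield
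\begin{equation}\label{V}
\|\Diff_V^m\phi_k\|_{\ell^2_kL^1L^2[I']}\ls2^{Cm}\big(\theta^{-3}\cI(I')^{1/2}\mathsf S+\theta^{1/2}\mathsf S^3+\kappa\big).
\end{equation}

\pfstep{Step 2: The bound on $I'$}
By Proposition~\ref{p:structure}(2)--(4) on $I'$,
\[
(\Box+2iA^{free,j}_{<k-m}\rd_j)\phi_k=-\Diff^m_{\bA^2(\phi,\phi)}\phi_k+O_{\ell^2N}(2^{Cm}\kappa).
\]
Apply Theorem~\ref{t:para} and square sum in $k$, using \eqref{fixed} at the endpoints. With Proposition~\ref{p:black}(6) and \eqref{V}, we get
\begin{equation}\label{close}
\mathsf S\le\Lambda\Big(M+2^{-cm}\mathsf S^3+2^{Cm}\big(\theta^{1/2}\mathsf S^3+\theta^{-3}\cI(I')^{1/2}\mathsf S+\kappa\big)\Big).
\end{equation}
Here $\Lambda=M^C$ does not depend on $m$, as long as $2^m\ge M^C$.

\pfstep{Step 3: Choice of parameters}
Let $X=5\Lambda M$. Choose $m$, then $\theta$, then $\delta$, so that $2^m\ge M^C$ and
\[
2^{-cm}X^6\le1,\qquad2^{Cm}\theta^{1/2}X^6\le1,\qquad2^{Cm}\theta^{-3}\delta X^2\le1.
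\]
Next put $X_1=C\theta^{-4}\delta^{-1}M^2X$ and $\Gamma=X_1^2$. Finally take $\eps\le\Gamma^{-C}$ so small that $2^{Cm}\kappa\le1$. Each of $2^m$, $\theta^{-1}$, $\delta^{-1}$, $\Gamma$, $\eps^{-1}$ can be taken to be at most a fixed power of $M$.

By Proposition~\ref{p:inter}, $I$ splits into $O(\theta^{-8}\delta^{-2}M^4)$ intervals on which $\cI\le\delta^2$. On each of them, \eqref{close} and the bootstrap principle give $\|\phi\|_{S^1}\le X$. By \eqref{lin}, $\|\phi\|_{S^1[I]}\le X_1$.

We have improved the bound $X_1^2$ to $X_1$. The same argument applies to every subinterval of $I$, so the bootstrap principle removes the initial assumption.
\end{proof}

\section{Counting concentrations}\label{s:conc}
\subsection{A monotonicity formula}
We use polar coordinates $(r,\om)$ about a given center, and an orthonormal frame $e_a$ tangent to the spheres. Let
\[
\chi=r^{3/2}\phi,\quad\alpha_a=F(\rd_t+\rd_r,e_a),\quad\underline\alpha_a=F(\rd_t-\rd_r,e_a),\quad\varrho=F_{0r},\quad\sigma^2=\sum_{a<b}F_{ab}^2.
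\]
Define the following functions of $(t,r)$, with integrals over $\mathbb S^3$:
\begin{align*}
\sa&=\int|(\bD_t+\bD_r)\chi|^2+r^3|\alpha|^2,&\ssb&=\int|(\bD_t-\bD_r)\chi|^2+r^3|\underline\alpha|^2,\\
\ssc_\phi&=\int\sum_a|\bD_a\chi|^2+\frac3{4r^2}|\chi|^2,&\ssc&=\ssc_\phi+\int r^3(\varrho^2+\sigma^2),\\
\se&=\tfrac14(\sa+\ssb)+\tfrac12\ssc,&\ssp&=\tfrac14(\ssb-\sa),
\end{align*}
and
\[
\ell=\int\frac{r^3}4F_{\mu\nu}F^{\mu\nu}=\int\frac{r^3}2(\sigma^2-\varrho^2-\alpha\cdot\underline\alpha).
\]
Then $\se\approx\int r^3(|F|^2+|\bD\phi|^2+r^{-2}|\phi|^2)$. By the Hardy and diamagnetic inequalities, $\int\se\,dr\ls M$. Conservation of energy and of momentum take the form
\begin{equation}\label{cons}
\rd_t\se+\rd_r\ssp=0,\qquad\rd_t\ssp+\rd_r(\se-\ssc)=\frac{\ssc-\ell}r.
\end{equation}
For the scalar part, multiply $\bD_t^2\chi=\bD_r^2\chi+r^{-2}(\Delta_{\mathbb S^3,A}-\frac34)\chi$ by $\overline{\bD_t\chi}$ and by $\overline{\bD_r\chi}$. For the Maxwell part, use the stress tensor, whose angular trace is $\varrho^2+\sigma^2-\frac14F_{\mu\nu}F^{\mu\nu}$. The force terms $F_{\mu\nu}J^\nu$ from the two parts cancel. Note that $|\ssp|,|\ell|\le\se$, and that the energy flux through an outgoing cone is $\se-\ssp=\frac12(\sa+\ssc)$.

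For $s>0$ and $r\le t$, let
\[
\rho=\sqrt{(t+s)^2-r^2},\qquad\gamma=\sqrt{\frac{t+s+r}{t+s-r}}\ge1,
\]
and put
\[
\mathsf m_s=\frac{(t+s)\se-r\ssp}\rho=\frac{\gamma(\sa+\ssc)+\gamma^{-1}(\ssb+\ssc)}4,\qquad\mathsf q_s=\frac{(t+s)\ssp-r(\se-\ssc)}\rho.
\]
By \eqref{cons}, $\rd_t(\rho\mathsf m_s)+\rd_r(\rho\mathsf q_s)=\ell$. It follows that
\begin{equation}\label{mono}
\rd_t\mathsf m_s+\rd_r\mathsf q_s=-\sB/\rho,\qquad\sB=\tfrac14(\gamma^2\sa+\gamma^{-2}\ssb)+\tfrac12\ssc-\ell.
\end{equation}
The Maxwell part of $\sB$ is $\int r^3(\frac14|\gamma\alpha+\gamma^{-1}\underline\alpha|^2+\varrho^2)$, so $\sB\ge\frac12\ssc_\phi$. Also $\mathsf m_s-\mathsf q_s=\frac12(\gamma\sa+\gamma^{-1}\ssc)$, and $\mathsf q_s=0$ at $r=0$.

Finally, $\ssc_\phi$ controls concentration:
\begin{equation}\label{sob}
\|\phi\|_{L^4(|x|\le R)}^2\ls M^{1/4}\Big(\int_0^{2R}\ssc_\phi\,dr\Big)^{3/4}.
\end{equation}
To see this, apply $\|f\|_{L^4}\ls\prod_i\|\rd_if\|_{L^2}^{1/4}$ to localizations of $|\phi|$ in polar coordinate charts on dyadic annuli, and sum the fourth powers. Three of the four derivatives are angular.

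\subsection{Decay in an isolated cone}
\begin{proposition}\label{p:cone}
Let $n\ge2$ be an integer and $0<t_0\le2^{-n}T$. If a solution on $[t_0,T]$ obeys $\int_{t_0}^{10T}\se(t_0,r)\,dr\le n^{-3}$, then $\|\phi(T)\|_{L^4(|x|\le4T)}\ls Mn^{-1/128}$.
\end{proposition}
\begin{proof}
We may assume that $n$ is large and $T=1$. By \eqref{cons},
\begin{equation}\label{ext}
\int_t^9\se(t,r)\,dr+\frac12\int_{t_0}^t(\sa+\ssc)(t',t')\,dt'\le n^{-3},\qquad t_0\le t\le1.
\end{equation}

\pfstep{Step 1: A moving vertex}
For $2^j<t\le2^{j+1}$ with $-n\le j<0$, take $s(t)=\max(2^{-n},n^{-4}2^j)$. Put $\mathsf M(t)=\int_0^t\mathsf m_{s(t)}dr$. On $r=t$ we have $\gamma\ls n^2$. So by \eqref{ext}, the total lateral flux in \eqref{mono} is $O(1/n)$.

When $s$ jumps up to $n^{-4}t$, the weight $\gamma$ decreases, and $\gamma^{-1}$ increases by at most $(s/t)^{1/2}=n^{-2}$. There are at most $n$ jumps. Hence
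\begin{equation}\label{almost}
\mathsf M(t_2)+\int_{t_1}^{t_2}\int_0^t\frac\sB\rho\,dr\,dt\le\mathsf M(t_1)+\frac{CM}n,\qquad2^{-n}<t_1\le t_2\le1.
\end{equation}
Initially $\gamma\approx1$ and $\mathsf M\ls M$. Moreover $\rho\le2t$. The range $[2^{-n},1]$ contains $\gtrsim n/\log n$ disjoint intervals $[\tau/n,\tau]$, so for one of them
\[
\int_{\tau/n}^\tau\int_0^t\sB\,dr\,\frac{dt}t\ls Mn^{-1/2}.
\]
In Steps 2 and 3 we rescale so that $\tau=1$. This preserves \eqref{ext}. By \eqref{sob} and \eqref{ext},
\begin{equation}\label{Jsmall}
\int_{1/n}^1\|J\|_{L^{4/3}(|x|\le4)}\,dt\ls M^{1/2}\int_{1/n}^1\|\phi\|_{L^4(|x|\le4)}\,dt\ls Mn^{-3/16}.
\end{equation}

\pfstep{Step 2: The Maxwell Lagrangian is small on average}
Let a superscript $\delta$ denote mollification in $x$ at scale $\delta=n^{-1/16}$. The field $F^\delta$ solves the Maxwell equations with current $J^\delta$. Use the local energy inequality from time $1/n$, and split the data at $|x|=1/n$. For $1/n\le t\le1$, this gives
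\[
\|F^\delta(t)\|_{L^2(|x|\le2)}\ls M(n\delta)^{-2}+n^{-3/2}+\delta^{-1}Mn^{-3/16}\ls Mn^{-1/8}.
\]
On the other hand, $F-F^\delta=dA'$ with $A'=A-A^\delta$, and $\|A'\|_{L^2}\ls\delta M$, $\|A'\|_{L^4}\ls M$.

Take a radial cutoff $\zeta\ge0$, supported in $(\frac14,1)\times\{|x|<2\}$ and equal to $1$ on $[\frac12,\frac34]\times\{|x|\le1\}$. Integrating by parts and using \eqref{Jsmall},
\[
\Big|\iint\zeta F_{\mu\nu}F^{\mu\nu}\Big|\ls\iint\zeta|F||F^\delta|+|\nabla\zeta||F||A'|+\zeta|J||A'|\ls M^2n^{-1/16}.
\]
The region $r\ge t$ contributes $O(n^{-3})$, and $\sB+\ell\ge0$ inside the cone. So, on $\Omega=\{\frac12\le t\le\frac34,\ r\le t\}$,
\begin{equation}\label{comoving}
\iint_\Omega\gamma^2\sa+\gamma^{-2}\ssb+2\ssc=4\iint_\Omega(\sB+\ell)\ls M^2n^{-1/16}.
\end{equation}

\pfstep{Step 3: The weighted energy is small}
The energy flux through the cone $t-r=u$ bounds $\int\ssc(t,t-u)\,dt$ by $CM$. Since $\gamma\ls u^{-1/2}$, we have $\iint_\Omega\gamma^{3/2}\ssc\ls M$. By H\"older's inequality and \eqref{comoving},
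\begin{align*}
\iint_\Omega\mathsf m_s&\ls\iint_\Omega\gamma^2\sa+\Big(\iint_\Omega\gamma^{-2}\ssb\Big)^{\frac12}\Big(\iint_\Omega\ssb\Big)^{\frac12}+\Big(\iint_\Omega\ssc\Big)^{\frac13}\Big(\iint_\Omega\gamma^{\frac32}\ssc\Big)^{\frac23}\\
&\ls M^2n^{-1/48}.
\end{align*}
So $\mathsf M\ls M^2n^{-1/48}$ at some time. Undo the rescaling. By \eqref{almost}, the same bound holds at $t=1$. As $\ssc_\phi\le4\mathsf m_s$, the proposition follows from \eqref{sob} and \eqref{ext}.
\end{proof}

\subsection{The number of active scales}
For $0<\eta<1$, call $(t,x,r)$ a \emph{bubble} if
\[
r^{-2}\int_{B(x,r)}|\phi(t)|^2\ge\eta^2.
\]
A dyadic number $T$ is \emph{active at $t_*$} if some bubble has $T/2<|t-t_*|+r\le T$.

\begin{proposition}\label{p:active}
At any time $t_*\in I$, the number of active scales is $O((M/\eta)^C)$.
\end{proposition}
\begin{proof}
Let $n$ be an integer of size $C(M/\eta)^{128}$. Let $\se^y$ be the density $\se$ with center $y$. Consider the measure
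\[
d\nu=(|F|^2+|\bD\phi|^2+|\phi|^4)(t_*)\,dx,
\]
which has mass $O(M^2)$. Let $T$ be active, with bubble $(t,x,r)$. By time reversal we may assume $t\ge t_*$. By \eqref{cons} and Hardy's inequality on a ball,
\[
\eta^2\ls\int_0^r\se^x(t)\le\int_0^T\se^x(t_*)\ls\nu(B(x,T))+\nu(B(x,T))^{1/2}.
\]
Thus $\nu(B(x,T))\gtrsim\eta^4$. We claim that, with $t_0=2^{-2n}T$,
\begin{equation}\label{annulus}
\int_{t_0}^{20T}\se^y(t_*,r')\,dr'>n^{-3}\qquad\text{for all }y\in B(x,T).
\end{equation}

Suppose not, and translate so that $y=0$ and $t_*=t_0$. Then $t\le2T$ and $B(x,r)\subset B(0,2T)$. By \eqref{cons} and Sobolev's inequality on annuli, $\|\phi(t)\|_{L^4(t\le|x'|\le4T)}\ls n^{-3/2}$.

If $t\ge2^{-n}T$, then Proposition~\ref{p:cone} applies on $[t_0,t]$, and
\[
\eta\ls\|\phi(t)\|_{L^4(B(x,r))}\ls Mn^{-1/128}.
\]
If $t<2^{-n}T$, then $r\ge T/4$. H\"older's inequality on $\{|x'|\le t\}$ then gives $\eta^2\ls2^{-2n}M+n^{-3}$. Both conclusions contradict the choice of $n$, which proves \eqref{annulus}.

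Now integrate \eqref{annulus} against $d\nu(y)$, and sum over the active $T$. The ranges $[2^{-2n}T,20T]$ overlap $O(n)$ times. Hence
\[
\#\{T\text{ active}\}\cdot\eta^4n^{-3}\ls n\int\!\!\int_0^\infty\se^y(t_*,r')\,dr'\,d\nu(y)\ls nM^3.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Let $\eps=M^{-C}$ be as in Proposition~\ref{p:ed}. Put $h=c\eps M^{-3}$ and $\eta=c\eps h$. Call $I'\subset I$ \emph{good} if there is no bubble with $t\in I'$ and $r\le|I'|/\eps$, and \emph{bad} otherwise.

\pfstep{Step 1: Good intervals obey \eqref{ED}}
Let $2^k|I'|\ge\eps$. Covering $\R^4$ by balls of radius $2^{-k}$ gives $|\phi_k|\ls\eta2^k$ on $I'$. By \eqref{fixed} we have $\|\Box\phi\|_{L^{4/3}}\ls M^3$, so $|\rd_t^2\phi_k|\ls M^32^{3k}$. Taylor's formula with step $h2^{-k}$ gives $|\rd_t\phi_k|\ls(\eta/h+hM^3)2^{2k}$. This proves \eqref{ED} if $c$ is small.

\pfstep{Step 2: There are few bad intervals}
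Let $I_1,\dots,I_L$ be bad intervals with disjoint interiors, and let $(t_j,x_j,r_j)$ be corresponding bubbles. For a set $S$ of indices, put
\[
d(S)=\max_{i,j\in S}\max(|t_i-t_j|,r_j).
\]
An index $j\in S$ with $r_j>d(S)/8$ has $|I_j|\ge\eps d(S)/8$. There are at most $C/\eps$ such indices. Sort the others into eight time windows of length $d(S)/8$. If $\#S\ge2C/\eps$, we find $S'\subset S$ with $\#S'\ge\#S/16$ and $d(S')\le d(S)/8$.

Iterating, we get nonempty sets $S_0\supset\dots\supset S_p$ with $p\ge\log_{16}(\eps L/2C)$. Let $t_*=t_j$ for some $j\in S_p$. Each $S_i$ contains a bubble with $d(S_i)/2\le|t-t_*|+r\le2d(S_i)$. So at least $p$ scales are active at $t_*$. By Proposition~\ref{p:active}, $L\le\exp(M^C)$.

\pfstep{Step 3: Conclusion}
Since $\phi$ is bounded, the cells of a sufficiently fine partition of $I$ are good. Join consecutive cells until the union first becomes bad, and then start again. Each bad union consists of a good interval and one cell. By Step 2, $I$ is thus partitioned into at most $\exp(M^C)$ good intervals. Proposition~\ref{p:ed}, \eqref{lin} and Lemma~\ref{l:A} complete the proof.\qed

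\section{The paradifferential parametrix}\label{s:para}
Here we prove Theorem~\ref{t:para}. We rescale so that $\varphi$ has frequency in $[\frac12,2]$. Since $\|B_{<k}\|_{L^1L^\infty[I]}\to0$ as $k\to-\infty$, we may replace $B_{<-m}$ by a finite sum of pieces $B_k=P_kB$, $k<-m$. Our bounds will not depend on the number of pieces.

Let $\chi(\xi)$ be a radial cutoff, equal to $1$ for $\frac15\le|\xi|\le5$ and supported in $\frac18\le|\xi|\le8$. Let $h\in C_c^\infty$ be real, with $h=|\xi|$ for $\frac1{16}\le|\xi|\le16$. We write $\om=\xi/|\xi|$, and $\Op$ for left quantization.

In this section the $\cX$ and $\cN$ norms of a function $u$ are those of $e^{-ith(D)}u$. For a family of operators $T(t)$ on $L^2$, they are those of $e^{-ith(D)}T(t)e^{ith(D)}$, with the operator norm. In this picture $D_t$ corresponds to $\mathcal DT=D_tT-[h(D),T]$.

\subsection{Symbol bounds}
For dyadic $\theta\ls1$, let $\Pi_\theta^\om$ form a smooth partition of unity which localizes the space-time frequency $(\tau,\eta)$ of a free wave to $|\om-\eta/\tau|\approx\theta$. There $|\tau-\om\cdot\eta|\approx|\eta|\theta^2$. Define the real symbols
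\[
a_k^\theta=\chi(\xi)\Pi_\theta^\om(\om\cdot B_k),\qquad\psi_k^\theta=(\rd_t-\om\cdot\nabla_x)^{-1}a_k^\theta,\qquad a=\sum_{k,\theta}a_k^\theta.
\]
Let $\nu$ run over caps of size $\theta$. Let $B_k^{\nu,\pm}$ be a smooth localization of $B_k$ to $\pm\tau>0$ and to $\eta/\tau$ within $O(\theta)$ of $\nu$. Put $\alpha_k^\theta(t)^2=\sum_{\nu,\pm}\|B_k^{\nu,\pm}(t)\|_{L^\infty}^2$. The $L^2L^6$ Strichartz estimate \cite{KT} and Bernstein's inequality give
\begin{equation}\label{alpha}
\|\alpha_k^\theta\|_{L^2}\ls2^{k/2}\theta^{1/2}M,\qquad\|\alpha_k^\theta\|_{L^\infty}\ls2^k\theta^{3/2}M.
\end{equation}

Say that a symbol $b$ has \emph{size $A$}, relative to $(k,\theta)$, if
\begin{equation}\label{size}
b=\sum_{n\in\mathbb Z^4}\sum_\nu b_{\nu n}(t,x)q_{\nu n}(\xi),\qquad\Big(\sum_\nu\|b_{\nu n}(t)\|_{L^\infty}^2\Big)^{1/2}\ls A\br n^{-10}\alpha_k^\theta(t).
\end{equation}
Here $|q_{\nu n}|\le1$ is supported in an enlargement of the sector $\nu$, and its kernel has first moment $O(\br n/\theta)$. This is the decomposability of \cite{RT,KST}.

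The symbol $a_k^\theta$ has size $\theta$, and $\nabla^j\psi_k^\theta$ has size $2^{(j-1)k}\theta^{-1}$. Indeed, the divergence condition gives $\om\cdot\hat B=(\om-\eta/\tau)\cdot\hat B$. So for $\xi$ in the sector $\nu$, the multiplier acting on $B_k^{\nu,\pm}$ is $A$ times a bump function in $(\xi,\eta)$, adapted to boxes of size $1\times\theta^3$ and $2^k\times(2^k\theta)^3$. A Fourier expansion in $\xi$ gives \eqref{size}. The same description gives
\begin{equation}\label{point}
|\nabla^j\rd_\xi^\beta\psi_k^\theta|\ls2^{jk}\theta^{\frac12-|\beta|}M.
\end{equation}
If $b$ has size $A$ and $p$ is any symbol, then at each time
\begin{align}
\|\Op(bp)\|&\ls A\alpha_k^\theta\|\Op(p)\|,\label{prod}\\
\|\Op(b)\Op(p)-\Op(bp)\|&\ls\theta^{-5/2}A\alpha_k^\theta\|\Op(\nabla_xp)\|.\label{comp}
\end{align}
The first bound follows from $\Op(bp)=\sum b_{\nu n}\Op(p)q_{\nu n}(D)$ and Cauchy-Schwarz in $\nu$. For the second, use $\|[q_{\nu n}(D),\Op(p)]\|\ls\br n\theta^{-1}\|\Op(\nabla_xp)\|$ and sum over the $O(\theta^{-3})$ caps.

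After conjugation by $e^{ith(D)}$, the operators $\Op(a_k^\theta)$ and $\Op(\nabla_x^2\psi_k^\theta)$ oscillate at time frequencies $\tau+|\xi|-|\xi+\eta|$. These have size $\approx2^k\theta^2$, since $(\tau+|\xi|)^2-|\xi+\eta|^2=2|\xi|(\tau-\om\cdot\eta)$. By \eqref{alpha} and \eqref{prod},
\begin{equation}\label{pieceN}
\|\Op(a_k^\theta)\|_\cN\ls\theta^{1/2}M,\qquad\|\Op(\nabla_x^2\psi_k^\theta)\|_\cN\ls2^k\theta^{-3/2}M.
\end{equation}

\subsection{Fixed-time $L^2$ bounds}
Let $\Sigma_*=\{(k,\theta):\theta\ge2^{k/400}\}$. For $\Sigma\subset\Sigma_*$, let $a_\Sigma$ and $\psi_\Sigma$ be the sums over $\Sigma$, and put $R_\Sigma=\Op(e^{i\psi_\Sigma})$. A \emph{phase} is a convex combination $\psi$ of spatial translates of such $\psi_\Sigma$. Put
\[
\Psi=\psi(t,x,\xi)-\psi(s,y,\xi),\qquad d=|t-s|+|x-y|.
\]
Using \eqref{point} and $\min(1,2^kd)\le(2^kd)^{1/10}$, we get
\begin{equation}\label{tame}
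|\rd_\xi^\beta\Psi|\le\eps_0d^{1/10}\quad\text{for }|\beta|\le20,\qquad\eps_0=CM2^{-m/20}\ll1.
\end{equation}

\begin{lemma}\label{l:L2}
For any phase, $R(t)=\Op(e^{i\psi})$ is invertible on $L^2$, and $\|R(t)^{\pm1}\|\le2$.
\end{lemma}
\begin{proof}
The kernel of $RR^*-1$ is a multiple of $\int e^{i(x-y)\cdot\xi}(e^{i\Psi}-1)d\xi$. By \eqref{tame} and five integrations by parts, it is $O(\eps_0\br{x-y}^{-9/2})$. So $\|RR^*-1\|\ls\eps_0$. The same holds along the norm continuous path $\Op(e^{i\lambda\psi})$, $0\le\lambda\le1$, which starts at the identity. The method of continuity gives invertibility.
\end{proof}

By \eqref{alpha} and \eqref{prod}, we also have
\begin{equation}\label{beta}
\|\Op(\nabla_xe^{i\psi})\|\ls\beta(t):=\sum_{\Sigma_*}\theta^{-1}\alpha_k^\theta(t),\qquad\|\beta\|_{L^2}\ls2^{-m/4}M\le1.
\end{equation}

\subsection{Space-time bounds}
\begin{lemma}\label{l:R}
For $\Sigma\subset\Sigma_*$ and $R=R_\Sigma$, we have
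\[
\|R^{\pm1}\|_\cX\ls M,\qquad\|\Op(a)R-\mathcal DR\|_\cN\ls M^2\Big(2^{-m/2}+\sum_{(k,\theta)\notin\Sigma}\theta^{1/2}\Big).
\]
\end{lemma}
\begin{proof}
Write $\psi=\psi_\Sigma$. Express $h(D)$ as an integral of translations, and use Taylor's formula. This gives
\[
[h(D),\Op(p)]=\Op(\nabla h\cdot D_xp)+\mathrm{Rem},
\]
where $\mathrm{Rem}$ is an integral, against a finite measure, of operators $\Op(\nabla_x^2p)$ composed on both sides with translations. Take $p=e^{i\psi}$, and recall that $(\rd_t-\om\cdot\nabla_x)\psi=a_\Sigma$. Apply \eqref{comp} to the pieces of $a_\Sigma$ and of $\nabla_x^2\psi$, and apply \eqref{prod} twice to $(\nabla_x\psi)^2e^{i\psi}$. By \eqref{beta},
\begin{equation}\label{DR}
\mathcal DR=\Op(a_\Sigma)R+E_1+E_2,\qquad\|E_1\|_{L^1}\ls2^{-m/2}M^2\le1.
\end{equation}
Here $E_2$ is an integral of operators $\Op(\nabla_x^2\psi)R$ composed with translations.

To bound $\|R\|_\cX$, fix an increment $s$. Let $\Sigma'\subset\Sigma$ be the part where $2^k\theta^2\le1/|s|$. Differentiating along the segment between the two phases, we get
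\[
\|R_\Sigma-R_{\Sigma'}\|_{L^2}\ls M\sum_{2^k\theta^2>1/|s|}(2^k\theta^2)^{-1/2}\theta^{1/2}\ls M|s|^{1/2}.
\]
By \eqref{DR}, $\mathcal DR_{\Sigma'}$ is the sum of a term of size $O(1)$ in $L^1$ and a term with $L^2$ norm
\[
\ls M\sum_{\Sigma'}(2^k\theta^2)^{1/2}\theta^{1/2}\ls M|s|^{-1/2}.
\]
So the increment of the conjugated $R_{\Sigma'}$ over time $s$ is $O(M|s|^{1/2})$ in $L^2$. This proves $\|R\|_\cX\ls M$. The bound for $R^{-1}$ follows from Lemma~\ref{l:L2} and the identity $T_1^{-1}-T_2^{-1}=T_1^{-1}(T_2-T_1)T_2^{-1}$.

The error bound now follows from \eqref{DR}, \eqref{pieceN} and Lemma~\ref{l:XN}(1).
\end{proof}

\subsection{Dispersive bounds}
\begin{lemma}\label{l:disp}
Let $R=\Op(e^{i\psi})$ for a phase $\psi$, and let $\hat g$ be supported in $\frac14\le|\xi|\le4$. Put $v=Re^{it|D|}g$.
\begin{enumerate}
\item If the support has radial width $O(\mu)$ and angular width $O(\mu')$, with $\mu'\le\mu\le1$, then
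\[
\|v\|_{L^\infty L^2\cap L^2L^6}+(\mu\mu')^{-1/2}\|v\|_{L^2L^\infty}+\mu'^{-3/2}\|v\|_{PW}\ls\|g\|_{L^2}.
\]
\item Let $H=\{t+\om_0\cdot x=t_1\}$ with $|\om_0|=1$, and $\zeta(\xi)=\xi-|\xi|\om_0$. Then
\[
\|Re^{it|D|}\zeta(D)g\|_{L^2(H)}\ls\|g\|_{L^2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1). Let $q$ be a bump function adapted to the support. The $TT^*$ kernel is
\[
K=\int e^{i(t-s)|\xi|+i(x-y)\cdot\xi}e^{i\Psi}q^2\,d\xi.
\]
We claim that $|K|\ls\mu\min(\mu'^3,d^{-3/2})$. It suffices to take $d\ge\mu'^{-2}$. Then by \eqref{tame}, each derivative of the amplitude costs at most $d^{1/2}$. If $|x-y|\le|t-s|/2$, integrate by parts three times in $|\xi|$. Otherwise fix $|\xi|$, and decompose the sphere by the distance $2^jd^{-1/2}$ to $\pm(x-y)/|x-y|$. Each angular integration by parts gains $2^{-j}$, so the integral over the sphere is $O(d^{-3/2})$.

The Strichartz bound now follows from Lemma~\ref{l:L2} and \cite{KT}, and the $L^2L^\infty$ bound from Young's inequality. On the support of $\hat g$ the phase depends on $\xi$ only through $\om$. So
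\[
v=\int e^{i\psi(t,x,\om)}g_\om(t+\om\cdot x)\,d\om,\qquad\int\|g_\om\|_{L^2(\R)}\,d\om\ls\mu'^{3/2}\|g\|_{L^2},
\]
which is the $PW$ bound.

(2). Parametrize $H$ by $x$, and take $q$ supported where $\chi=1$. For each component $\zeta_i$, the $TT^*$ kernel is $\int e^{i(x-y)\cdot\zeta}e^{i\Psi}\zeta_i^2q^2d\xi$. The map $\xi\mapsto\zeta$ is injective for $\om\ne\om_0$, with Jacobian $1-\om\cdot\om_0\approx|\zeta|^2$. If we replace $\Psi$ by its value at $\om_0$, we obtain a bounded Fourier multiplier conjugated by a unimodular function.

Decompose the difference into the regions $|\om-\om_0|\approx\theta$. Let $z=x-y$, split into components parallel and orthogonal to $\om_0$, and put $z_\theta=(\theta^2z_\parallel,\theta z_\perp)$. In the variables $(\theta^{-2}\zeta_\parallel,\theta^{-1}\zeta_\perp)$, the function $(\om-\om_0)/\theta$ is smooth with uniform bounds. So by \eqref{tame}, $\Psi(\om)-\Psi(\om_0)$ and its derivatives are
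\[
O(\theta d^{1/10})=O(\theta^{4/5}\br{z_\theta}^{1/10}).
\]
Five integrations by parts bound this piece of the kernel by $C\theta^{4/5}\cdot\theta^5\br{z_\theta}^{-9/2}$. This has $L^1$ norm $O(\theta^{4/5})$, which is summable.
\end{proof}

\subsection{Proof of Theorem~\ref{t:para}}
Normalize the bracket on the right of the theorem to be $1$. Let $u_\pm=1_I(|D|\pm D_t)\varphi$. By \eqref{half} and Lemma~\ref{l:cross},
\[
(D_t-h(D)-\Op(a))u_+=g,\qquad\|g\|_\cN\ls1+2^{-m/6}M\|u_-\|_{\cX_-},
\]
where $g$ includes Dirac masses at the endpoints of $I$. Write $\|w\|_\sharp=\|(D_t-h(D))w\|_\cN$. For $R=R_\Sigma$, the function $w=R^{-1}u_+$ solves
\[
(D_t-h(D))w=R^{-1}\big(g+(\Op(a)R-\mathcal DR)w\big).
\]
By Lemmas~\ref{l:XN} and~\ref{l:R},
\begin{equation}\label{w}
\|w\|_\cX\ls\|w\|_\sharp\ls M\|g\|_\cN+M^3\Big(2^{-m/2}+\sum_{(k,\theta)\notin\Sigma}\theta^{1/2}\Big)\|w\|_\cX.
\end{equation}

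\pfstep{Step 1: The $\cX$ bound}
Take $\Sigma=\Sigma_*$. The sum in \eqref{w} is then $O(2^{-m/800})$, so the last term can be absorbed. Thus $\|u_+\|_{\cX_+}\ls M^2\|g\|_\cN$. Time reversal gives the corresponding bound for $u_-$. Adding the two, we obtain $\|u_\pm\|_{\cX_\pm}\ls M^2$ and $\|g\|_\cN\ls1$. This controls the $L^\infty L^2$ and $X_\infty^{0,1/2}$ norms.

\pfstep{Step 2: A parametrix adapted to $l$}
Fix $l\le0$, and take
\[
\Sigma=\{(k,\theta)\in\Sigma_*:\ \theta\ge2^{-|k-2l|/2}\}.
\]
The sum in \eqref{w} is $O(1)$, and $\|w\|_\cX\ls M^3$ by Step 1. So $u_+=Rw$ with $\|w\|_\sharp\ls M^6$.

Let $R^y$ be the operator with phase $\psi_\Sigma(t,x+y,\xi)$. By \eqref{alpha} and \eqref{prod},
\[
\|R^y-R\|_{L^2}\ls M\sum_k\min(1,2^k|y|)\,2^{-k/2}2^{|k-2l|/4}\ls M2^{-l}\br{2^{2l}y}.
\]
Let $\bar R$ be the average of $R^y$ against a Schwartz function of integral $1$ and scale $2^{-2l}$, with Fourier support in $|\eta|\le2^{2l-10}$. Then $\bar R$ moves frequencies by at most $2^{2l-10}$, and $\|\bar R\|_\cX\ls M$. Let $\tilde P$ be a smooth multiplier equal to $1$ on $[\frac12,2]$ and supported in $[\frac13,3]$. We have
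\begin{equation}\label{Rbar}
\|u_+-\tilde P\bar Rw\|_{L^2L^2}\ls M^C2^{-l}.
\end{equation}
By Lemma~\ref{l:XN}(3), the bounds of Lemma~\ref{l:disp} remain true for $\bar Rw'$, with $\|w'\|_\sharp$ in place of $\|g\|_{L^2}$, whenever $w'$ is a Fourier localization of $w$ to the stated support. Taking $l=0$ and using Bernstein's inequality for the error in \eqref{Rbar}, we get $\|u_+\|_{L^2L^6}\ls M^C$.

\pfstep{Step 3: The $S(l)$ bound}
Let $l<0$, and let $Q$ localize smoothly to $|\tau-|\xi||\le2^{2l-10}$. Then $\|(1-Q)u_+\|_{L^2L^2}\ls M^22^{-l}$. By \eqref{Sl} and \eqref{Rbar}, we may therefore replace $u_+$ by $Q\tilde P\bar Rw$.

The multiplier $\mathcal Q=P_\cC P_l^\om Q\tilde P$ has a uniformly integrable kernel and bounded space-time frequency support. All sides of $\cC$ have length at least $2^{2l}$. Hence $\mathcal Q\bar Rw=\mathcal Q\bar Rw_{\cC,\om}$, where $w_{\cC,\om}$ is the sharp Fourier localization of $w$ to a slight enlargement of the intersection of $\cC$ with the sector $\om$. These sets have bounded overlap. By Minkowski's inequality,
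\[
\sum_\om\sup_{\mu,\mu'}\sum_\cC\|w_{\cC,\om}\|_\sharp^2\ls\|w\|_\sharp^2.
\]
So it suffices to show that $\|\mathcal Q\bar Rw'\|_Z\ls M\|w'\|_\sharp$ for $w'=w_{\cC,\om}$.

Lemma~\ref{l:disp}(1) gives all the components of $Z$ except $NE$. The tangential derivatives on the null hyperplane $H$ are the components of $\zeta(D)-\om_0(D_t-|D|)$. Now
\[
\|(D_t-|D|)\mathcal Q\bar Rw'\|_{L^2L^2}\ls\|\bar Rw'\|_\cX\ls M\|w'\|_\sharp.
\]
By \eqref{beta}, with $\zeta$ smoothly truncated to $|\xi|\approx1$, the same bound holds for $\mathcal Q[\zeta(D),\bar R]w'$. Both functions have bounded space-time frequency, so their $L^2L^2$ norms control their traces on $H$. The remaining term $\mathcal Q\bar R\zeta(D)w'$ is bounded by Lemma~\ref{l:disp}(2).

We have shown that $\|u_+\|_{S_0}\ls M^C$, and the same holds for $u_-$ by time reversal. Extend $\varphi$ by free waves. Its gradient is a sum of order zero multipliers applied to $u_\pm$, and of two truncated free waves of norm $O(1)$. This proves the theorem.\qed

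\end{document}
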